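\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue]{hyperref}
\usepackage[margin=1.18in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}

\begin{document}
\title{Cyclic covers and Kodaira fibrations of slope $58/21$}
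\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Kodaira fibrations with $c_1^2/c_2=58/21$. This answers the question of whether the value $8/3$ of Catanese and Rollenske can be exceeded. The surfaces are cyclic triple covers of a product of curves. Their branch divisor comes from an explicit smooth curve of genus $5$ that lies in a product of two curves of genus $2$ and is \'etale over both factors. The same examples show that a double \'etale Kodaira fibration need not be standard.
\end{abstract}
\maketitle

\section{Introduction}\label{S:intro}

In this paper we construct complete families of smooth curves whose total spaces have large Chern slope. A \emph{Kodaira fibration} is a smooth non-isotrivial morphism $S\to B$, with connected fibers, from a smooth projective surface onto a curve. Its \emph{slope} is
\[
\nu(S)=c_1^2(S)/c_2(S).
\]
The first examples were found by Kodaira \cite{kodaira}, Atiyah \cite{atiyah}, and Hirzebruch \cite{hirzebruch}. The signature of $S$ is positive, so $\nu(S)>2$, and Liu \cite{liu} proved that $\nu(S)<3$. Two recent preprints \cite{gap1, gap2} bound the slope away from $3$. In the other direction, Catanese and Rollenske \cite{CR}, responding to a question of LeBrun, constructed examples with $\nu(S)=8/3$. This has remained the largest value in the literature (see \cite{polizzi, gap1}), and Catanese lists the existence of a Kodaira fibration with $\nu(S)>8/3$ as an open problem in \cite[Section 6]{catanese}.

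We use the classical method of taking a cyclic cover of a product of curves, branched along a smooth divisor that is \'etale over both factors. Covers of this kind are studied in \cite{BD, CR, LLR, CP}, among other places. In the examples built there, the branch divisor comes from graphs of automorphisms of a curve. Ours comes instead from a correspondence that cannot be reduced to automorphisms on any finite cover.

We state three results. The numerical mechanism behind them is illustrated in Section \ref{S:density}.

\smallskip
\noindent
\textbf{Theorem A.} \emph{There is a Kodaira fibration $S$, with base of genus $10$ and fibers of genus $64$, such that
\[
c_1^2(S)=6264,\qquad c_2(S)=2268,\qquad \nu(S)=\frac{58}{21}=2.7619\ldots
\]
Moreover, every rational number in the interval $(2,58/21]$ is the slope of a Kodaira fibration.}
\smallskip

The surface $S$ is a cyclic triple cover of a product of two curves of genus $10$. Its branch divisor is an \'etale pullback of the curve $D$ in the next theorem. We give equations for this curve in Sections \ref{S:family} and \ref{S:correspondence}.

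\smallskip
\noindent
\textbf{Theorem B.} \emph{There are curves $B$ and $F$ of genus $2$, and a smooth curve $D\subset B\times F$ of genus $5$, such that both projections $D\to B$ and $D\to F$ are \'etale of degree $4$.}
\smallskip

In the terminology of \cite{CR}, the surface $S$ is a \emph{double \'etale} Kodaira fibration. Such a fibration is called \emph{standard} if its branch divisor becomes a disjoint union of graphs of automorphisms after pulling back to the square of a common \'etale cover of the two factors. Lee, L\"onne, and Rollenske \cite{LLR} ask whether such a common cover always exists, and Causin and Polizzi \cite{CP} note that no non-standard example was known. The answer is negative, even if ramified covers are allowed.

\smallskip
\noindent
\textbf{Theorem C.} \emph{Let $D\subset B\times F$ be the curve constructed for Theorem B. There is no curve $C$ with finite morphisms $C\to B$ and $C\to F$ such that the preimage of $D$ in $C\times C$ is a union of graphs of automorphisms. In particular, the double \'etale Kodaira fibration $S$ is not standard.}
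\smallskip

Theorem B is proved in Section \ref{S:correspondence}, and Theorems A and C in Section \ref{S:new}. Every computation can be checked by hand; the two longer ones are placed in Section \ref{S:computations}. We do not determine the supremum of the slopes of Kodaira fibrations.

\subsection{Slopes and the density of the branch divisor}\label{S:density}
Let $\Delta\subset B\times F$ be a smooth divisor, \'etale over both factors and of degree $n$ over $B$. Following \cite{CR}, we measure it by
\[
\alpha=\frac{n}{g(F)-1}.
\]
This number does not change when $B$ and $F$ are replaced by \'etale covers. By Proposition \ref{P:invariants}, a cyclic triple cover branched along $\Delta$ has slope
\[
2+\frac{4\alpha}{9+3\alpha}.
\]
The diagonal in the square of a genus $2$ curve has $\alpha=1$ and gives slope $7/3$. Catanese and Rollenske found three automorphisms of a genus $2$ curve with disjoint graphs, which gives $\alpha=3$ and slope $8/3$. The curve of Theorem B has $\alpha=4$ and gives slope $58/21$.

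To reach $\alpha=4$, we need a genus $5$ curve with two \'etale maps $f$ and $f'$ of degree $4$ onto curves of genus $2$. We write down a one-parameter family of such maps, with source
\[
w^2=u^{12}+Au^9+Cu^6+Au^3+1.
\]
The point $(A,C)$ traces out a plane curve, and a double point of this plane curve provides a source with two maps. The image of $(f,f')$ is in general singular. However, if $f_*f'^*f'_*f^*$ is multiplication by an integer $\tau$ on $\HH^1$, then the image cycle has arithmetic genus $25-2\tau$. We exhibit a double point with $\tau=10$.

\subsection{Notation and conventions}
We work over $\CC$. Unless stated otherwise, curves are smooth, projective, and connected. An affine equation denotes the smooth projective model of the curve that it defines. For a finite morphism $f$ of curves, $f^*$ and $f_*$ denote pullback and trace, both on integral cohomology and on $1$-forms.

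\section{Cyclic covers of a product of curves}\label{S:cyclic}

Let $B$ and $F$ be curves of genera $b\geq 2$ and $h\geq 2$, and set $\omega=\pr_F^*K_F$ on $B\times F$. Let $\Delta\subset B\times F$ be a nonempty smooth divisor, possibly disconnected, which is \'etale over both factors and has degree $n$ over $B$. Set $\psi=n(2b-2)$. Both $\pr_B^*K_B$ and $\omega$ restrict to $K_\Delta$, which has degree $\psi$. By adjunction,
\begin{equation}\label{E:psi}
\omega\cdot\Delta=\psi,\qquad \Delta^2=-\psi .
\end{equation}

\begin{construction}\label{C:cyclic}
Suppose that $L^{r}\simeq\cO(\Delta)$ for a line bundle $L$ and an integer $r\geq 2$. Let $\pi\colon S\to B\times F$ be the associated $\mu_r$-cover branched along $\Delta$; see \cite[Proposition 4.1.6]{laz}. Let $\varphi=\pr_B\circ\,\pi$. The divisor $\Delta$ meets every fiber of $\pr_B$ transversally in $n$ points. Hence every fiber of $\varphi$ is a smooth $\mu_r$-cover of $F$, totally ramified over $n$ points. It is therefore connected, and its genus $g$ satisfies
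\[
2g-2=r(2h-2)+(r-1)n .
\]
\end{construction}

We compute the invariants of $S$ from the eigenbundles of the Hodge bundle $\EE=\varphi_*\omega_{S/B}$. Their degrees are given by the expression that Fedorchuk obtains for cyclic covers of pointed rational curves \cite[Sections 3--4]{fedorchuk}, here with no boundary terms. The resulting formula for the slope is known \cite{CR}.

\begin{prop}\label{P:invariants}
In Construction \ref{C:cyclic}, we have $\EE=\bigoplus_{j=0}^{r-1}\EE_j$, where
\[
\deg\EE_j=\frac{j(r-j)}{2r^2}\,\psi .
\]
The morphism $\varphi$ is a Kodaira fibration, and
\[
c_2(S)=(2b-2)(2g-2),\qquad c_1^2(S)=2c_2(S)+\frac{r^2-1}{r}\,\psi .
\]
In terms of $\alpha=n/(h-1)$, its slope is
\[
\nu(S)=2+\frac{(r^2-1)\alpha}{r\bigl(2r+(r-1)\alpha\bigr)} .
\]
\end{prop}

\begin{proof}
We have $\pi_*\cO_S=\bigoplus_{j=0}^{r-1}L^{-j}$ and $\omega_{S/B}=\pi^*(\omega\otimes L^{r-1})$. Hence $\EE$ is the sum of the bundles $\EE_j=(\pr_B)_*(\omega\otimes L^j)$. The bundle $\EE_0$ is trivial. For $j\geq 1$, the first higher direct image of $\omega\otimes L^j$ vanishes, because $L$ has positive degree on the fibers. The Grothendieck--Riemann--Roch formula and \eqref{E:psi} give
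\[
\deg\EE_j=\frac12\Bigl(\omega+\frac jr\Delta\Bigr)\cdot\frac jr\Delta=\frac{j(r-j)}{2r^2}\,\psi .
\]
Summing over $j$, we find $\deg\EE=(r^2-1)\psi/12r$. This is positive, so $\varphi$ is not isotrivial.

Since $\varphi$ is smooth, the Euler characteristic of $S$ is the product of those of the base and the fiber, and Noether's formula reads $\omega_{S/B}^2=12\deg\EE$. Finally,
\[
c_1^2(S)=\omega_{S/B}^2+2(2b-2)(2g-2).
\]
The stated formulas follow.
\end{proof}

The root $L$ exists after an \'etale pullback. We need the following case of this well-known fact.

\begin{lemma}\label{L:root}
Let $B$ and $F$ have genus $2$, and let $D$ be a divisor on $B\times F$. There are connected \'etale covers $\widetilde B\to B$ and $\widetilde F\to F$ of degree $9$ such that the pullback $\widetilde D$ of $D$ is divisible by $3$ in $\Pic(\widetilde B\times\widetilde F)$.
\end{lemma}

\begin{proof}
Choose a basis $\xi_1,\dots,\xi_4$ of $\HH^1(B,\ZZ)$. By the K\"unneth formula,
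\[
[D]=\theta_B\otimes 1+1\otimes\theta_F+\sum_{i=1}^4\xi_i\otimes\eta_i,
\]
where $\theta_B\in\HH^2(B,\ZZ)$, $\theta_F\in\HH^2(F,\ZZ)$, and $\eta_i\in\HH^1(F,\ZZ)$. Choose a plane in $\HH^1(B,\FF_3)$ containing the reductions of $\xi_1,\xi_2$, and a plane in $\HH^1(F,\FF_3)$ containing the reductions of $\eta_3,\eta_4$. Let $\widetilde B$ and $\widetilde F$ be the corresponding connected $(\ZZ/3)^2$-covers.

The pullbacks of $\xi_1,\xi_2,\eta_3,\eta_4$ vanish modulo $3$ by construction. So do the pullbacks of $\theta_B$ and $\theta_F$, because the covers have degree $9$. Thus $[\widetilde D]=3\gamma$ for an integral class $\gamma$, necessarily of type $(1,1)$. By the Lefschetz theorem on $(1,1)$-classes, $\gamma=c_1(L_0)$ for a line bundle $L_0$. Then $\cO(\widetilde D)\otimes L_0^{-3}$ lies in the divisible group $\Pic^0(\widetilde B\times\widetilde F)$, and the lemma follows.
\end{proof}

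\section{A family of \'etale covers of genus two curves}\label{S:family}

\begin{definition}\label{D:family}
We call $k\in\CC$ \emph{admissible} if $k^2\notin\{0,1,4,-8\}$. For admissible $k$, we set
\[
\rho_k(u)=\frac{u(u^3+k)}{ku^3+1},\qquad z_k=2k-\frac4k,\qquad a_k=2+\frac{4(k^2-4)^3}{27k^4},
\]
and
\[
W_k(u)=u^6-z_ku^3+1,\qquad P_k(u)=u^{12}+A_ku^9+C_ku^6+A_ku^3+1,
\]
where
\begin{equation}\label{E:AC}
\begin{aligned}
27A_k&=-4k^5-6k^3+78k+40k^{-1},\\
27C_k&=-k^6-22k^4+63k^2+106+16k^{-2}.
\end{aligned}
\end{equation}
We define the curves
\[
B_k\colon\ y^2=x^6-a_kx^3+1,\qquad\qquad D_k\colon\ w^2=P_k(u).
\]
\end{definition}

We have $a_k\neq 2$, and $a_k+2=4(k^2-1)(k^2+8)^2/27k^4\neq0$. Hence $B_k$ has genus $2$. The map $\rho_k\colon\PP^1\to\PP^1$ has degree $4$, and
\begin{equation}\label{E:derivative}
\rho_k'(u)=\frac{k\,W_k(u)}{(ku^3+1)^2}.
\end{equation}
In other words, $kW_k$ is the Wronskian of the numerator and the denominator of $\rho_k$. It has degree $6$, so its divisor of zeros is the whole ramification divisor of $\rho_k$.

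The constants in Definition \ref{D:family} are chosen so that the following identity holds. We prove it in Section \ref{S:factorization}.

\begin{lemma}\label{L:identity}
If $k$ is admissible and $x=\rho_k(u)$, then
\[
x^6-a_kx^3+1=\frac{W_k(u)^2\,P_k(u)}{(ku^3+1)^6}.
\]
\end{lemma}

\begin{prop}\label{P:etale}
If $k$ is admissible, then $D_k$ has genus $5$, and
\[
f_k\colon D_k\to B_k,\qquad (u,w)\mapsto\left(\rho_k(u),\ \frac{W_k(u)\,w}{(ku^3+1)^3}\right)
\]
is \'etale of degree $4$. Moreover,
\begin{equation}\label{E:forms}
f_k^*\Bigl(\frac{dx}{y}\Bigr)=k(ku^3+1)\frac{du}{w},\qquad
f_k^*\Bigl(\frac{x\,dx}{y}\Bigr)=ku(u^3+k)\frac{du}{w}.
\end{equation}
\end{prop}

\begin{proof}
The six roots of $x^6-a_kx^3+1$ are distinct. By Lemma \ref{L:identity}, their pullback under $\rho_k$ is the divisor of zeros of $W_k^2P_k$. Let $u_0$ be a root of $P_k$, and let $e$ be the ramification index of $\rho_k$ at $u_0$. Then
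\[
e=2(e-1)+\ord_{u_0}P_k,
\]
which forces $\ord_{u_0}P_k=1$. So $P_k$ has twelve distinct roots, and $D_k$ has genus $5$.

The map $f_k$ is well defined by Lemma \ref{L:identity}. It covers $\rho_k$ and so has degree $4$. Since $2\cdot5-2=4(2\cdot2-2)$, the Riemann--Hurwitz formula shows that it is \'etale. Formulas \eqref{E:forms} follow from \eqref{E:derivative}.
\end{proof}

When two members of the family have the same source, we obtain a correspondence between their targets. We now compute its action on holomorphic forms.

\begin{prop}\label{P:trace}
Suppose that $k$ and $l$ are admissible and $P_k=P_l$, so that $D_k=D_l$. Then the endomorphism $f_{k*}f_l^*f_{l*}f_k^*$ of $\HH^0(B_k,K_{B_k})$ is multiplication by
\[
\tau(k,l)=\left(1+3\,\frac{1-kl}{1-k^2}\right)\left(1+3\,\frac{1-kl}{1-l^2}\right).
\]
\end{prop}

\begin{proof}
The forms $dx/y$ and $x\,dx/y$ are a basis of the holomorphic forms on $B_k$, and likewise on $B_l$. By \eqref{E:forms},
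\[
f_l^*\Bigl(\frac{dx}{y}\Bigr)=\frac lk\cdot\frac{lu^3+1}{ku^3+1}\cdot f_k^*\Bigl(\frac{dx}{y}\Bigr),
\qquad
f_l^*\Bigl(\frac{x\,dx}{y}\Bigr)=\frac lk\cdot\frac{u^3+l}{u^3+k}\cdot f_k^*\Bigl(\frac{x\,dx}{y}\Bigr).
\]
A general fiber of $f_k$ maps bijectively onto a fiber of $\rho_k$. Therefore
\[
f_{k*}f_l^*\Bigl(\frac{dx}{y}\Bigr)=\frac lk\,h_0(x)\,\frac{dx}{y},\qquad
f_{k*}f_l^*\Bigl(\frac{x\,dx}{y}\Bigr)=\frac lk\,h_1(x)\,\frac{x\,dx}{y},
\]
where
\[
h_0(x)=\sum_{\rho_k(u)=x}\frac{lu^3+1}{ku^3+1},\qquad
h_1(x)=\sum_{\rho_k(u)=x}\frac{u^3+l}{u^3+k}.
\]
The trace of a holomorphic form is holomorphic, so $h_0(x)$ and $xh_1(x)$ are polynomials of degree at most $1$. On the other hand, $\rho_k$ commutes with multiplication by cube roots of unity, so $h_0$ and $h_1$ are rational functions of $x^3$. Hence both are constant.

We evaluate $h_0$ at $x=0$, where the fiber consists of $u=0$ and the three roots of $u^3=-k$. We evaluate $h_1$ at $x=\infty$, where the fiber consists of $u=\infty$ and the three roots of $u^3=-1/k$. The result is
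\[
h_0=h_1=1+3\,\frac{1-kl}{1-k^2}.
\]
Thus $f_{k*}f_l^*$ is the scalar $lh_0/k$ in the chosen bases. Exchanging $k$ and $l$ computes $f_{l*}f_k^*$, and the product of the two scalars is $\tau(k,l)$.
\end{proof}

\section{A smooth \'etale correspondence}\label{S:correspondence}

Fix complex numbers $k$ and $l$ with
\[
(k+l)^2=16-5\sqrt7,\qquad (k-l)^2=3\sqrt7-8 .
\]
Equivalently,
\begin{equation}\label{E:parameters}
s:=k^2+l^2=4-\sqrt7,\qquad p:=kl=6-2\sqrt7 .
\end{equation}
Since $16-5\sqrt7>0>3\sqrt7-8$, the number $k^2-l^2$ is nonzero and purely imaginary. As $k^2+l^2$ is real, neither $k^2$ nor $l^2$ is real. In particular, $k$ and $l$ are admissible. The next lemma is verified in Section \ref{S:verification}.

\begin{lemma}\label{L:parameters}
For $k$ and $l$ as in \eqref{E:parameters}, we have $P_k=P_l$ and $\tau(k,l)=10$.
\end{lemma}

We set
\[
B=B_k,\qquad F=B_l,\qquad D=D_k=D_l .
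\]
Together with Proposition \ref{P:etale}, the following result proves Theorem B.

\begin{theorem}\label{T:embedding}
The morphism $(f_k,f_l)\colon D\to B\times F$ is a closed embedding.
\end{theorem}

\begin{proof}
Let $\Theta=f_{k*}f_l^*f_{l*}f_k^*$. By Proposition \ref{P:trace} and Lemma \ref{L:parameters}, $\Theta$ is multiplication by $10$ on $\HH^{1,0}(B)$. By complex conjugation the same holds on $\HH^{0,1}(B)$, and hence on $\HH^1(B,\ZZ)$.

Let $\Gamma\subset B\times F$ be the reduced image of $D$, and let $m$ be the degree of $D\to\Gamma$. Both $f_k$ and $f_l$ factor through the normalization of $\Gamma$. So each of $f_{k*}f_l^*$ and $f_{l*}f_k^*$ is $m$ times a homomorphism of integral cohomology groups. It follows that $m^2$ divides $10$, and so $m=1$.

Thus $D$ is the normalization of $\Gamma$, and $\Gamma$ has degree $4$ over each factor. We compute $\Gamma^2$ from the K\"unneth decomposition of $[\Gamma]$. The components in $\HH^2(B)$ and $\HH^2(F)$ contribute $2\cdot4\cdot4$. The component in $\HH^1(B)\otimes\HH^1(F)$ contributes $-\tr(\Theta\mid\HH^1(B,\ZZ))$. (This is the Lefschetz formula for the composition of $\Gamma$ with its transpose.) Therefore
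\[
\Gamma^2=32-4\cdot10=-8 .
\]
We also have $K_{B\times F}\cdot\Gamma=4\cdot2+4\cdot2=16$. By adjunction,
\[
p_a(\Gamma)=1+\tfrac12(16-8)=5=g(D).
\]
An integral curve whose arithmetic genus equals the genus of its normalization is smooth. Hence $D\to\Gamma$ is an isomorphism.
\end{proof}

\begin{remark}
Ihara's theory of congruence relations \cite{ihara} suggests where to look for such a correspondence. Suppose that a genus $2$ curve $X$ over $\FF_9$ has exactly two rational points. In $X\times X^{(3)}$, the graphs of the two Frobenius maps $X\to X^{(3)}$ and $X^{(3)}\to X$ meet in two points. Their union has bidegree $(4,4)$ and arithmetic genus $5$, as $D$ does. An example is $y^2=(x^3-x)^2+c$, where $c$ and $c-1$ are nonsquares in $\FF_9$. We expect $D$ to be a Hecke correspondence, for a prime of norm $3$ in $\QQ(\sqrt7)$, that lifts this union. We neither prove nor use this interpretation.
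\end{remark}

\section{New Kodaira fibrations}\label{S:new}

We keep the notation of Section \ref{S:correspondence} and identify $D$ with its image in $B\times F$.

\subsection{Proof of Theorem A}
Apply Lemma \ref{L:root} to $D$. The curves $\widetilde B$ and $\widetilde F$ have genus $10$. The divisor $\widetilde D$ is smooth and is \'etale of degree $n=36$ over each of them, so $\psi=36\cdot18=648$.

Let $S\to\widetilde B\times\widetilde F$ be the cyclic triple cover of Construction \ref{C:cyclic}. By Proposition \ref{P:invariants}, both $S\to\widetilde B$ and $S\to\widetilde F$ are Kodaira fibrations. Their fibers satisfy $2g-2=3\cdot18+2\cdot36=126$, so $g=64$. The eigenbundles $\EE_1$ and $\EE_2$ each have degree $72$, and
\[
c_2(S)=18\cdot126=2268,\qquad c_1^2(S)=2\cdot2268+12\cdot144=6264 .
\]
Hence $\nu(S)=58/21=2+16/21$.

For the second statement, write a rational number in $(2,58/21)$ as
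\[
2+\frac{16}{21}\cdot\frac{d}{e},
\]
with integers $0<d<e$. Take a connected \'etale cover of $\widetilde B$ of degree $d$, and let $B'$ be a double cover of it branched at $36(e-d)$ points. Then $B'\to\widetilde B$ has degree $2d$, and $2g(B')-2=36e$. The pullback $S'\to B'$ of $S\to\widetilde B$ is a Kodaira fibration with
\[
\omega_{S'/B'}^2=2d\cdot1728,\qquad c_2(S')=36e\cdot126 .
\]
Its slope is $2+\omega_{S'/B'}^2/c_2(S')=2+16d/21e$. \qed

\subsection{Proof of Theorem C}
We first show that $\rho_k$ and $\rho_l$ have no common quotient.

\begin{lemma}\label{L:no-quotient}
There are no nonconstant rational functions $R_1$ and $R_2$ with $R_1\circ\rho_k=R_2\circ\rho_l$.
\end{lemma}

\begin{proof}
Both $\rho_k$ and $\rho_l$ send $u=1$ and $u=-1$ to $1$. By \eqref{E:derivative},
\[
\rho_k'(1)=-\frac{2(k-2)}{k+1},\qquad \rho_k'(-1)=\frac{2(k+2)}{k-1},
\]
and similarly for $l$. These four numbers are nonzero.

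Suppose that $R_1$ and $R_2$ exist. After composing both with one M\"obius transformation, we may assume that $R_1(1)=R_2(1)=0$. They then vanish at $1$ to the same order $m\geq1$, with leading coefficients $\gamma_1$ and $\gamma_2$, say. Comparing leading terms at $u=\pm1$ gives
\[
\gamma_1\,\rho_k'(\pm1)^m=\gamma_2\,\rho_l'(\pm1)^m .
\]
Hence $\zeta^m=1$, where
\[
\zeta=\frac{\rho_k'(-1)\,\rho_l'(1)}{\rho_k'(1)\,\rho_l'(-1)}
=\frac{(k^2+3k+2)(l^2-3l+2)}{(k^2-3k+2)(l^2+3l+2)}=\frac{M+N}{M-N}
\]
and
\[
M=p^2+2s+4-9p=22-8\sqrt7,\qquad N=3(k-l)(2-p).
\]
We have $(2-p)^2=2M$ and $18/M=11+4\sqrt7$. So
\[
\frac{N^2}{M^2}=(3\sqrt7-8)(11+4\sqrt7)=\sqrt7-4,
\]
and therefore
\[
\zeta+\zeta^{-1}+2=\frac{4}{1-N^2/M^2}=\frac{4}{5-\sqrt7}.
\]
The norm of this number from $\QQ(\sqrt7)$ to $\QQ$ is $8/9$, so it is not an algebraic integer. This contradicts $\zeta^m=1$.
\end{proof}

Suppose now that $e_1\colon C\to B$ and $e_2\colon C\to F$ are finite, and that the preimage of $D$ in $C\times C$ is a union of graphs of automorphisms. The curve $C$ has genus at least $2$, so there is a nonconstant $\Aut(C)$-invariant morphism $\phi\colon C\to\PP^1$.

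For any $d\in D$, any $c_1\in e_1^{-1}(f_k(d))$, and any $c_2\in e_2^{-1}(f_l(d))$, the point $(c_1,c_2)$ lies on one of the graphs. Hence $\phi(c_1)=\phi(c_2)$. Since $f_k$ and $f_l$ are surjective, $\phi$ is constant on the fibers of $e_1$ and on the fibers of $e_2$. It therefore descends to nonconstant rational functions $\phi_1$ on $B$ and $\phi_2$ on $F$, and
\[
\phi_1\circ f_k=\phi_2\circ f_l .
\]
The maps $f_k$ and $f_l$ commute with the hyperelliptic involutions, which we denote by $\iota$. So the same relation holds for the functions $\phi_i+\iota^*\phi_i$, and for the functions $\phi_i\cdot\iota^*\phi_i$. All of these are rational functions of $x$. At least one of the two pairs is nonconstant, because $\phi_1$ is nonconstant. This contradicts Lemma \ref{L:no-quotient} and proves the first statement of Theorem C.

A common cover of $\widetilde B$ and $\widetilde F$ is also a common cover of $B$ and $F$, and on its square the preimages of $\widetilde D$ and $D$ agree. Hence $S$ is not standard. \qed

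\section{Computing the branch polynomials}\label{S:computations}

This section contains the proofs of Lemmas \ref{L:identity} and \ref{L:parameters}.

\subsection{The factorization}\label{S:factorization}

\begin{proof}[Proof of Lemma \ref{L:identity}]
Here $k$ is any admissible number. Put
\[
t=u^3,\qquad z=t+t^{-1},\qquad c=a_k-2=\frac{4(k^2-4)^3}{27k^4}.
\]
We have $x^3=t(t+k)^3/(kt+1)^3$, and
\begin{align*}
t(t+k)^3-(kt+1)^3&=t(t^2-1)(z+3k-k^3),\\
(t+k)(kt+1)&=t(kz+k^2+1).
\end{align*}
Since $x^6-a_kx^3+1=(x^3-1)^2-cx^3$, it follows that
\[
(kt+1)^6\,(x^6-a_kx^3+1)=t^4G(z),
\]
where $G$ is the monic quartic
\[
G(z)=(z^2-4)(z+3k-k^3)^2-c\,(kz+k^2+1)^3 .
\]
We also have $W_k=t(z-z_k)$ and $P_k=t^2(z^2+A_kz+C_k-2)$. So we must show that
\begin{equation}\label{E:G}
G(z)=(z-z_k)^2(z^2+A_kz+C_k-2).
\end{equation}

At $z=z_k$, the factors appearing in $G$ take the values
\[
z_k^2-4=\frac{4(k^2-1)(k^2-4)}{k^2},\qquad z_k+3k-k^3=-\frac{(k^2-1)(k^2-4)}{k},
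\]
and $kz_k+k^2+1=3(k^2-1)$. Hence the two terms of $G$ have the same nonzero value $4(k^2-1)^3(k^2-4)^3/k^4$ at $z_k$. Their logarithmic derivatives also agree there, because
\[
\frac{k(k^2-2)}{(k^2-1)(k^2-4)}-\frac{2k}{(k^2-1)(k^2-4)}=\frac{k}{k^2-1}.
\]
Thus $G(z)=(z-z_k)^2q(z)$ for a monic quadratic $q$.

To determine $q$, we evaluate at $z=\pm2$. We have $G(\pm2)=-c(k\pm1)^6$ and $z_k\mp2=2(k\mp2)(k\pm1)/k$. Therefore
\[
q(\pm2)=\frac{4-k^2}{27k^2}\,(k\pm2)^2(k\pm1)^4=\frac{4-k^2}{27k^2}\,\bigl(k^3+5k\pm(4k^2+2)\bigr)^2 .
\]
Writing $q(z)=z^2+Az+C-2$, we obtain
\begin{align*}
A&=\frac{q(2)-q(-2)}{4}=\frac{(4-k^2)(k^2+5)(4k^2+2)}{27k},\\
C+2&=\frac{q(2)+q(-2)}{2}=\frac{(4-k^2)(k^6+26k^4+41k^2+4)}{27k^2}.
\end{align*}
Expanding and comparing with \eqref{E:AC} gives $A=A_k$ and $C=C_k$. This proves \eqref{E:G}.
\end{proof}

\subsection{The double point}\label{S:verification}

\begin{proof}[Proof of Lemma \ref{L:parameters}]
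From $s=4-\sqrt7$ and $p=6-2\sqrt7$ we get
\[
s^2=23-8\sqrt7,\qquad sp=38-14\sqrt7,\qquad p^2=64-24\sqrt7,
\]
and
\[
\frac1p=\frac{3+\sqrt7}{4},\qquad \frac1{p^2}=\frac{8+3\sqrt7}{8}.
\]
Recall that $k^2\neq l^2$. Taking divided differences in \eqref{E:AC}, we find
\begin{align*}
27\,\frac{A_k-A_l}{k-l}&=-4(s^2+sp-p^2)-6(s+p)+78-\frac{40}{p}\\
&=(12-8\sqrt7)+(-60+18\sqrt7)+78-(30+10\sqrt7)=0,
\end{align*}
and
\begin{align*}
27\,\frac{C_k-C_l}{k^2-l^2}&=-(s^2-p^2)-22s+63-\frac{16}{p^2}\\
&=(41-16\sqrt7)+(-88+22\sqrt7)+63-(16+6\sqrt7)=0 .
\end{align*}
Hence $P_k=P_l$.

Finally, we expand the product defining $\tau(k,l)$, using $(1-k^2)(1-l^2)=1-s+p^2$:
\[
\tau(k,l)=1+\frac{3(1-p)(5-s-3p)}{1-s+p^2}
=1+\frac{3\,(2\sqrt7-5)(7\sqrt7-17)}{61-23\sqrt7}.
\]
Since $(2\sqrt7-5)(7\sqrt7-17)=183-69\sqrt7=3(61-23\sqrt7)$, we conclude that $\tau(k,l)=10$.
\end{proof}

\end{document}
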